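\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand\C{\mathbb{C}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\bV{\mathbb{V}}
\newcommand\bA{\mathbb{A}}
\newcommand\one{\mathbf{1}}
\newcommand\fh{\mathfrak{h}}
\newcommand\fa{\mathfrak{a}}
\newcommand\fz{\mathfrak{z}}
\newcommand\fS{\mathfrak{S}}
\newcommand\cA{\mathcal{A}}
\newcommand\cC{\mathcal{C}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\se{\mathsf{e}}
\newcommand\bmu{{\boldsymbol\mu}}
\newcommand\GL{\mathrm{GL}}
\newcommand\SL{\mathrm{SL}}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exp}{Exp}
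\DeclareMathOperator{\ch}{ch}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{eg}[theo]{Example}
\numberwithin{equation}{section}
\setenumerate[1]{label=(\alph*)}

\begin{document}

\title{Affine diagrammatics and skein modules of Seifert manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a finite formula for the generic skein module of every closed oriented Seifert manifold with orientable base. It holds for $\GL_n$ and for all simply connected simple groups, including $F_4$. In type $A$ we evaluate it in terms of Kac polynomials. This gives in closed form the dimensions of the $\GL_n$ skein modules of all these manifolds, and of the $\SL_n$ skein module of any closed oriented surface times a circle.
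\end{abstract}

\subjclass[2020]{57K31, 18M30, 17B37, 16G20}
\keywords{Skein module, affine category, string net, Soergel bimodule, Seifert manifold, Kac polynomial}

\maketitle
\tableofcontents

\section{Introduction}

A graphical calculus for the representations of a quantum group can be drawn in any oriented $3$-manifold $M$. Imposing its relations in every embedded ball produces the \emph{skein module} $\Sk_G(M)$. When $M$ is closed and $q$ is generic, this space is finite-dimensional \cite{GJS23}. The proof gives no formula, and a central problem in the subject is to find the dimension and to explain what it counts; see the introduction of \cite{GJV24}.

Most known answers concern $G=\SL_2$, where the calculus is the Kauffman bracket. They cover lens spaces \cite{HP93}, the $3$-torus \cite{Car17,Gil18}, torus bundles \cite{Kin23}, and many small Seifert manifolds \cite{DKS24}. For the product of a closed surface $\Sigma_g$ of genus $g$ with a circle, the dimension is $2^{2g+1}+2g-1$ by \cite{GM19,DW21}. In higher rank, the $3$-torus was treated for $\GL_n$ and $\SL_n$ in \cite{GJV24}, and torus bundles for $\GL_n$ in \cite{BJVV25}. Those computations rest on double affine Hecke algebras and are special to genus one. An approach through gauge theory is proposed in \cite{Pei26}.

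In type $F_4$, a graphical calculus was constructed by Savage and Westbury \cite{SW22}. They also defined its \emph{affine} version, following \cite{MS21}, by placing diagrams on a cylinder, and they proposed using it to study skein theory in this type. The goal of the present paper is to carry this out in all types at once. Diagrams for the affine category on a surface $\Sigma$ are skeins in $\Sigma\times S^1$, so the natural manifolds to consider are the Seifert manifolds.

Let $G$ be a simply connected simple group or $\GL_n$. Let $\Sigma$ be an oriented surface of genus $g$ with $k\ge1$ boundary circles, and let $M$ be obtained from $\Sigma\times S^1$ by Dehn fillings with Seifert invariants $(r_1,p_1),\dots,(r_k,p_k)$, where $r_i\ge1$. Every closed oriented Seifert manifold with orientable base has this form. Put $e=\sum_i p_i/r_i$. The extended affine Weyl group $\Gamma$ acts on the maximal torus of $G$, with translations acting through powers of $q$. We call the components of the fixed loci of its subgroups \emph{flats}; they form finitely many orbits. Our main result (Theorem~\ref{main}) is an isomorphism
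\[
    \Sk_G(M)\cong\bigoplus_{S\in\{\text{flats}\}/\Gamma}(C_S\otimes\Theta_S)^{\Xi_S}.
\]
Here $\Theta_S$ is an explicit finite-dimensional space determined by the Seifert invariants, and the group $\Xi_S$ acts through a finite quotient. The \emph{cuspidal space} $C_S$ is finite-dimensional and depends neither on $q$ nor on the $(r_i,p_i)$. It is spanned by diagrams on $\Sigma$ for the Soergel bimodules of the finite group fixing $S$.

In type $A$ we compute the cuspidal spaces, and the answer is a count of quiver representations. Consider the quiver with a central vertex carrying $g$ loops and $k$ legs, the $i$-th leg having $r_i-1$ further vertices. Let $A_\alpha(u)$ be its Kac polynomial, which counts absolutely indecomposable representations of dimension vector $\alpha$ over a field with $u$ elements, and let $\alpha_0$ be the dimension at the central vertex. We show (Theorem~\ref{GL}) that, if $e\ne0$,
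\begin{equation}\label{introGL}
    \sum_{n\ge0}\dim\Sk_{\GL_n}(M)\,t^n=\prod_{m\ge1}(1-t^m)^{-c_m},
    \qquad c_m=m\,|e|\sum_{\alpha_0=m}A_\alpha(1).
\end{equation}
The same theorem gives the exponents when $e=0$. For $\Sigma_g\times S^1$ they are $c_m=A_{g,m}(1)$, where $A_{g,m}$ is the Kac polynomial of the quiver with one vertex and $g$ loops. For $\SL_n$ we prove (Theorem~\ref{SL}) that
\begin{equation}\label{introSL}
    \dim\Sk_{\SL_n}(\Sigma_g\times S^1)
    =\sum_{d\mid n}d\,J_{2g}(d)\sum_{\lambda\vdash n/d}\gcd(\lambda)
    \prod_{m\ge1}\binom{A_{d(g-1)+1,\,m}(1)+a_m(\lambda)-1}{a_m(\lambda)},
\end{equation}
where $a_m(\lambda)$ is the number of parts of $\lambda$ equal to $m$, and $J_{2g}(d)$ is the number of surjections $\Z^{2g}\to\Z/d$. The case $n=2$ is the theorem of \cite{GM19,DW21}, and the case $g=1$ is that of \cite{GJV24}. For $n=3$ the dimension is $3^{2g+1}+6g^2-2g-2$.

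The proof has three stages. In Section~\ref{sec:functor} we embed the affine category in a category of bimodules. In Section~\ref{sec:filling} we show that these bimodules are locally Soergel bimodules, and we express $\Sk_G(M)$ as the coinvariants of an equivariant sheaf on a torus. In Sections~\ref{sec:cusp} and~\ref{sec:main} we filter this sheaf and show that taking coinvariants is exact on the filtration. Type $A$ is treated in Section~\ref{sec:A}.

Several ideas come from elsewhere. The embedding is a quantum form of the Kostant--Whittaker reduction of \cite{BF08}; it uses Sevostyanov's generators \cite{Sev00} and the method behind the dynamical Weyl group \cite{EV02}. A geometric description of the affine category, to which it is closely related, was conjectured in \cite{CK18} and proved there for $\SL_n$. The local analysis follows \cite{BG80,Soe92}. Hecke categories on surfaces are studied, in a derived setting, in \cite{BGN17}. Our filtration is modelled on cohomological integrality theorems such as \cite{BDIKP25}, and the appearance of Kac polynomials parallels the purity conjecture for character varieties discussed in \cite{HLRV13}.

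We obtain closed formulas for the cuspidal spaces only in type $A$. For $F_4$ and the other types, Theorem~\ref{main} reduces the problem to finite linear algebra for each $g$ and $k$, which we carry out only for lens spaces (Example~\ref{lens}). We do not treat nonorientable bases.

\section{The affine category and string nets}\label{sec:nets}

In this section we fix notation and record two general facts about diagrams on surfaces.

Let $X$ be the character lattice of $G$, with its usual invariant form. We write $\Phi$, $\alpha_i$, $Q$, $W$ and $\rho$ for the roots, simple roots, root lattice, Weyl group and half sum of positive roots. Let $\fh=X\otimes\C$, and let $Y\subseteq X\otimes\Q$ be the lattice dual to $X$. Fix a positive transcendental number $q=\exp(h)$, and put $\tau=\pi\sqrt{-1}/h$. Skein modules have their generic dimension at this value of $q$. Let $\cM$ be the ribbon category of finite-dimensional $U_q$-modules with weights in $X$, with positive quantum dimensions.

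For $\lambda\in X\otimes\Q$, let $\se^\lambda$ be the function $x\mapsto q^{2(\lambda,x)}$ on $\fh$. Linear combinations of these are \emph{exponential polynomials}. Put
\[
    T=\fh/\tau Y,\qquad R=\C[T]=\bigoplus_{\lambda\in X}\C\se^\lambda,\qquad Z=R^W,\qquad
    \delta=\sum_{w\in W}\det(w)\se^{w\rho}.
\]
The derived group of $G$ is simply connected. Hence there are $\omega_i\in X$ with $(\omega_i,\alpha_j^\vee)=\delta_{ij}$, the ring $R$ is free over $Z$, and the stabilizer in $W$ of $y\in T$ is generated by the $s_\alpha$ with $\se^\alpha(y)=1$ (theorems of Pittie and Steinberg). A point of the scheme $T$ is \emph{regular} if $\delta^2$ does not vanish there. The map $T\to\Spec Z$ is \'etale at such points.

The groups $H=W\ltimes\tau Y$ and $\Gamma=W\ltimes X$ act on $\fh$ by affine maps. The group $\Gamma$ acts on $T$ properly and cocompactly, and its stabilizers embed in $W$. Let $t_\nu$ be the operator $f(x)\mapsto f(x+\nu)$, and let $D=\bigoplus_{\nu\in X}Rt_\nu$.

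\begin{defin}
The \emph{affine category} $\cA$ has the same objects as $\cM$. Its morphisms $V\to V'$ are the skeins in $[0,1]^2\times S^1$ from $V$ to $V'$.
\end{defin}

This is the affinization of $\cM$ in the sense of \cite{MS21}, and it is pivotal. In type $F_4$ it receives a monoidal functor from the affine category of \cite{SW22}.

For a linear pivotal category $\cC$, let $N(\Sigma;\cC)$ be the space of \emph{string nets}: closed $\cC$-diagrams in the interior of $\Sigma$, modulo the relations that hold in discs. The definition also applies to a pivotal $2$-category, once the regions along the boundary are labelled. The surface $\Sigma$ is a disc with $l=2g+k-1$ bands, and the cutting formula \cite{Wal06} gives
\begin{equation}\label{coend}
    N(\Sigma;\cC)=\int^{V_1,\dots,V_l\in\cC}\cC\big(\one,\langle V_1,\dots,V_l\rangle\big),
\end{equation}
where $\langle V_1,\dots,V_l\rangle$ is a tensor product in which each $V_j$ and each $V_j^*$ occurs once. We call the $V_j$ the \emph{labels} of a net, and the morphism its \emph{coupon}. The cutting formula for skein modules \cite{Wal06,GJS23} gives the same coend, so
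\[
    \Sk_G(\Sigma\times S^1)=N(\Sigma;\cA).
\]
The algebra $\Tr\cC=\int^{U}\cC(U,U)$ acts on $N(\Sigma;\cC)$ at each boundary circle, by adding a parallel loop with the boundary on its right. Thus $\Tr\cA$ is the skein algebra of the torus.

\begin{lem}\label{pivot}
There are odd integers $w_1,\dots,w_k$ with the following property. If the pivotal structure is multiplied by a monoidal automorphism $u$ of the identity functor, then the action of $[\varphi]\in\Tr\cC$ on \eqref{coend} at the $i$-th circle is replaced by that of $[u^{w_i}\varphi]$.
\end{lem}

\begin{proof}
Immerse $\Sigma$ in the plane with the bands drawn as caps: $g$ interlaced pairs, followed by $k-1$ separate ones. Then \eqref{coend} involves only duals on one side. The boundary circles have rotation numbers $w_i\in\{\pm1,\pm(2g-1)\}$. To push a loop labelled $U$ into the bands, one tensors the labels with iterated duals of $U$ and joins adjacent ends by coevaluations. After one circuit, $U$ has become its $2w_i$-fold dual. The pivotal structure is used only to identify this object with $U$.
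\end{proof}

\begin{lem}\label{euler}
Let $\cC$ be additive, with bounded homotopy category $K^b\cC$. The map $N(\Sigma;\cC)\to N(\Sigma;K^b\cC)$ has a retraction under which a boundary loop labelled by a complex $F$ acts as $\sum_j(-1)^j[1_{F^j}]$.
\end{lem}

\begin{proof}
Forget the differentials, and regard a graded object as a sum of objects of $\cC$ tensored with graded vector spaces. The latter form a symmetric category under the Koszul sign rule, so their contribution to a net contracts to a scalar. This respects local relations and has the stated effect on loops. A null-homotopic coupon gives zero, because the terms coming from the differentials at the two ends of each band cancel.
\end{proof}

\section{The functor to bimodules}\label{sec:functor}

In this section we realize $\cA$ as a category of $Z$-bimodules. We use the coproduct $\Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i$, as in \cite{SW22}. Modules in category $\cO$ are graded by $\fh$, so $K_\lambda$ acts on them for every $\lambda\in\fh$. Let $M(x)$ be the Verma module with generator $v_+$ of weight $x-\rho$. We refer to \cite[Ch.~5]{VY20} for the standard properties of $\cO$.

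The category $\cA$ acts on $\cO$ by $N\mapsto V\otimes N$, with strands winding around $N$ by means of the braiding \cite{MS21}. In particular, $\End_\cA(\one)=Z$ acts on $M(x)$ by evaluation at $x$; we denote this $Z$-module by $\C_x$. We regard $\cA(V,V')$ as a $Z$-module by placing $Z$ to the right of the strands. We need the following result of Joseph and Letzter.

\begin{theo}[\cite{JL94,JL95}; see also \cite{VY20}]\label{JL}
The $Z$-module $\cA(V,\one)$ is projective of rank $\dim V[0]$. For every $x\in\fh$, the map $\cA(V,\one)\otimes_Z\C_x\to\Hom_\cO(V\otimes M(x),M(x))$ is injective.
\end{theo}

Indeed, $\cA(V,\one)$ is the multiplicity space of $V$ in the locally finite part of $U_q$, so these are the theorems on separation of variables and on annihilators of Verma modules. The case of $\GL_n$ follows from that of $\SL_n$, by grading by the central degree of the winding strand. By duality, $\cA(V,V')$ is projective of rank $\sum_\nu\dim V[\nu]\dim V'[\nu]$.

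Let $R_\nu$ be the $(Z,R)$-bimodule $R$ on which $z\in Z$ acts by $t_\nu(z)$.

\begin{theo}\label{kappa}
There is a fully faithful monoidal functor $\kappa$ from $\cA$ to $Z$-bimodules, defined over $\Q(q^{\Q})$, such that $\kappa(V)\otimes_ZR$ is filtered by the bimodules $V[\nu]\otimes R_\nu$.
\end{theo}

\begin{proof}
We may assume that the weights of $V$ lie in one coset $\nu_0+Q$.

\emph{Step 1: Whittaker coinvariants.}
Let $\beta$ be a skew-symmetric endomorphism of $X\otimes\Q$ with $(\beta\alpha_i,\alpha_j)=\frac12(\alpha_i,\alpha_j)$ for $i<j$. Put $\vartheta=1-\beta$ and $f_i=F_iK_{\beta\alpha_i}$. Verma modules are free of rank one over the algebra generated by the $f_i$. This algebra has a character $f_i\mapsto1$ \cite{Sev00}, since the Serre relations become the identities $\sum_j(-1)^j\genfrac{[}{]}{0pt}{}{n}{j}_iq_i^{\pm j(n-1)}=0$. So the right exact functor
\[
    \bV(N)=N\big/\textstyle\sum_i(f_i-1)N
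\]
is exact on modules with Verma flags, and $\bV(M(x))=\C v_+$.

For $v\in V[\nu]$ and $n\in N$, let $[v,n]\in\bV(V\otimes N)$ be the class of $v\otimes K_{\vartheta\nu}n$. Put
\[
    c_i(\nu)=(\alpha_i+2\beta\alpha_i,\nu)/(\alpha_i,\alpha_i).
\]
Then $c_i(Q)\subseteq\Z$ and $c_i(\alpha_i)=1$. Let $k_i$ act on $V[\nu]$ by $q^{(\alpha_i,\alpha_i)c_i(\nu)}$. From $\Delta(f_i)=f_i\otimes K_{-\vartheta\alpha_i}+K_{\beta\alpha_i}\otimes f_i$ we get $[f_iv,n]+[k_iv,f_in]=[v,n]$, that is,
\begin{equation}\label{Li}
    [v,f_in]=[L_iv,n],\qquad L_i=(1-f_i)k_i^{-1}\in\End(V).
\end{equation}
Hence $v\mapsto[v,v_+]$ maps $V$ onto $\bV(V\otimes M(x))$, and it is an isomorphism by dimension. A morphism $\varphi\in\cA(V,V')$ thus gives a matrix $\varphi(x)\colon V\to V'$ of exponential polynomials.

\emph{Step 2: periodicity.}
For $\xi\in Y$ there is a one-dimensional module $\C(\tau\xi)$ of weight $\tau\xi$. Its double braiding with $\cM$ is trivial, and $M(x)\otimes\C(\tau\xi)=M(x+\tau\xi)$. The natural map $N\otimes\C(\tau\xi)\to N$, $n\otimes1\mapsto Kn$, where $K=K_{-\tau\vartheta^*\xi}$, commutes with the $f_i$. Applied to $V\otimes N$, it sends $[v,n\otimes1]$ to $[v,Kn]$. Hence $\varphi(x+\tau\xi)=\varphi(x)$, so the entries of $\varphi(x)$ lie in $R$.

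\emph{Step 3: the definition of $\kappa$.}
Let $U_i$ be generated by $E_i$, $F_i$ and the $K_\lambda$. On each simple $U_i$-summand of $V$, the operator $L_i$ is triangular with distinct eigenvalues $q^{-(\alpha_i,\alpha_i)c_i(\nu)}$. So it has complex powers, and we can define an involution of $V$-valued functions on $\fh$ by
\[
    (\sigma_is)(x)=L_i^{(x,\alpha_i^\vee)}s(s_ix).
\]
If $j=(x,\alpha_i^\vee)$ is a positive integer, then $v_+\mapsto f_i^jv_+$ embeds $M(s_ix)$ in $M(x)$. This embedding induces the identity on $\bV$, and $L_i^j$ on $\bV(V\otimes-)$ by \eqref{Li}. A map of Verma modules is unique up to a scalar, and an exponential polynomial is determined by its values at the sufficiently dominant points of $X$. It follows that the $\sigma_i$ commute with the $\varphi(x)$ and satisfy the braid relations. So they define an action of $W$.

Put $\eta=-\sum_ic_i(\nu_0)\omega_i$ and $\tilde\kappa(V)=V\otimes\se^\eta R$. On $V\otimes\se^\eta$, the operator $\sigma_i$ is diagonal in an eigenbasis of $L_i$, with entries $(\se^{\alpha_i})^{c_i(\nu_0-\nu)}$. Thus $\tilde\kappa(V)$ is a $W$-equivariant vector bundle on $T$, and $s_\alpha$ acts trivially on its fibres where $\se^\alpha=1$. All stabilizers therefore act trivially on fibres, and the bundle descends: $\kappa(V):=\tilde\kappa(V)^W$ is a projective right $Z$-module with $\kappa(V)\otimes_ZR=\tilde\kappa(V)$. The endomorphisms $z\otimes1_V$ give the left action of $Z$. The Verma flag of $V\otimes M(x)$ gives the required filtration.

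\emph{Step 4: the monoidal structure.}
Let $s\in\kappa(V')$. Suppose that the points $x+\nu$, for $\nu$ a weight of $V$, lie in distinct $H$-orbits. Then $N=V\otimes M(x)$ is a direct sum of Verma modules. Define
\[
    J_s(x)\colon\bV(N)\to\bV(V'\otimes N),\qquad n\mapsto[s(x+\nu),n],
\]
where $n$ generates a summand $M(x+\nu)$. This is natural in $V$ and $V'$, balanced over $Z$, and associative. The entries of $J_s$ are ratios of exponential polynomials. Since $\sigma_is=s$, equation \eqref{Li} shows that $J_s$ commutes with the embeddings of Step 3, so $J_s$ is $W$-equivariant.

We claim that $J_s$ has no poles. A pole would lie on a hyperplane on which some $(x,\alpha^\vee)$ is constant, and by equivariance we may take $\alpha=\alpha_i$. Near a very general point of this hyperplane, the action of $Z$ splits $N$ holomorphically into summands whose Verma subquotients have highest weights on a single $\alpha_i$-string. In such a summand, the weight spaces on that string form a $U_i$-module $N'$, and $N'$ maps onto $\bV$ of the summand. Write
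\[
    s=\sum_va_v\,\se^{-c_v\alpha_i/2}\,v,\qquad L_iv=q^{-(\alpha_i,\alpha_i)c_v}v,
\]
where $v$ runs over an eigenbasis of $V'$. Each $a_v$ is $s_i$-invariant, and its exponents pair integrally with $\alpha_i^\vee$. So it is the Harish-Chandra image of a central element $\hat a_v$ of $U_i$. Let $K_v$ act on vectors of weight $x'-\rho$ by $\se^{-c_v\alpha_i/2}(x')$. By \eqref{Li}, the map $n\mapsto\sum_v[v,K_v\hat a_vn]$ on $N'$ is unchanged when $n$ is replaced by $f_in$. It agrees with $J_s$ on highest weight vectors. Hence it equals $J_s$ off the hyperplane, and it is holomorphic. This proves the claim.

By Step 2, the formation of $J_s$ commutes with translation by $\tau Y$, so the exponents of $J_s$ lie in the same coset of $X$ as those of $s$. We obtain a map $\kappa(V')\otimes_Z\tilde\kappa(V)\to\tilde\kappa(V'\otimes V)$. It respects the filtrations coming from the Verma flag of $N$. On the subquotient for $M(x+\nu)$ it is the isomorphism $s\mapsto s(x+\nu)$ from $\kappa(V')\otimes_Z\C_{x+\nu}$ to $V'$. So it is an isomorphism, and $\kappa$ is monoidal.

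\emph{Step 5: full faithfulness.}
Every closed point of $\Spec Z$ is the image of some $x$ with $M(x)$ simple. By Theorem~\ref{JL}, a nonzero element of $\cA(V,\one)\otimes_Z\C_x$ gives a surjection $V\otimes M(x)\to M(x)$, which $\bV$ does not kill. By duality, the map from $\cA(V,V')$ to the right $Z$-module homomorphisms $\kappa(V)\to\kappa(V')$ is injective on every fibre. So it is a split injection. The bimodule homomorphisms contain its image and have the same rank, so they equal the image.
\end{proof}

\section{Local structure and Dehn filling}\label{sec:filling}

In this section we describe $\cA$ near a regular point, and use the description to glue in solid tori.

\subsection{Soergel bimodules}

For a point $y$ of the scheme $T$, let $\Gamma_y$ be the subgroup of $\Gamma$ fixing the closure of $y$ pointwise. Let $\Phi_y$ be the set of roots $\alpha$ with $\se^\alpha(y)=q^{j(\alpha,\alpha)}$ for some $j\in\Z$. This equation defines the fixed locus in $T$ of the reflection $x\mapsto s_\alpha x+j\alpha$, and these reflections are the only nontrivial elements of $W\ltimes Q$ that fix a hypersurface. Those fixing $y$ generate a normal subgroup $W_y\cong W(\Phi_y)$ of $\Gamma_y$. If $y$ is regular, the condition $j>0$ defines a positive system $\Phi_y^+$. Then $\Gamma_y=W_y\rtimes\Omega_y$, where $\Omega_y$ is the stabilizer of $\Phi_y^+$.

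Let $\Gamma'=W'\rtimes\Omega'$ be a group of this kind, acting on a ring $\Lambda$. The ring will be a polynomial ring, a local ring of $T$, or a completion of one. Let $\Lambda_\gamma$ be the regular bimodule with left action twisted by $\gamma$. Let $\cH(\Lambda,\Gamma')$ be the additive Karoubian monoidal category of bimodules generated by the $B_s=\Lambda\otimes_{\Lambda^s}\Lambda$, for $s$ a simple reflection, and the $\Lambda_\omega$, $\omega\in\Omega'$. We use the following standard facts \cite{Soe92,EW16,Rou06}.
\begin{itemize}
\item Over the fraction field, each object $B$ is a sum of bimodules $\Lambda_\gamma$, with multiplicities $m_\gamma$. Its \emph{support} is $\{\gamma:m_\gamma\ne0\}$. In the graded and complete local cases, the indecomposable objects are the $B_w\otimes\Lambda_\omega$, and the support of $B_w$ is the Bruhat interval below $w$.
\item The category has a pivotal structure for which a loop labelled $B$ around $f\in\Lambda$ evaluates to $\sum_\gamma m_\gamma\det(\gamma)\gamma(f)$. On $B_s$ it is the usual one, given by the Demazure operator.
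\item Each $\gamma\in\Gamma'$ has an invertible Rouquier complex $F_\gamma$, independent of reduced expressions up to homotopy. Here $F_s=(B_s\to\Lambda)$, with $B_s$ in degree zero. We write $[\gamma]\in\Tr\cH(\Lambda,\Gamma')$ for its Euler characteristic, which is generically the class of $\Lambda_\gamma$.
\end{itemize}

\subsection{Loops}

For $\varphi\in\End_\cA(V)$, let $\varphi_\nu\in R$ be its trace on the subquotient $V[\nu]\otimes R_\nu$. Define
\[
    \Pi\colon\Tr\cA\to D,\qquad\Pi[\varphi]=\sum_\nu\varphi_\nu t_\nu.
\]
Put $D_{\lambda,\nu}=q^{(\lambda,\nu)}\se^\lambda t_\nu$. The group $\SL_2(\Z)$ acts on the algebra $D$ through the indices $(\lambda,\nu)$.

\begin{lem}\label{Pi}
An element $b\in\Tr\cA$ acts on the skein module $Z$ of the solid torus by $\delta^{-1}\Pi(b)\delta$. The map $\Pi$ is an $\SL_2(\Z)$-equivariant algebra homomorphism to $D^W$. It carries the half-turn of the annulus to the transposition $ft_\nu\mapsto t_{-\nu}f$.
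\end{lem}

\begin{proof}
Evaluate a loop $[\varphi]$ around $z\in Z$ on the finite-dimensional simple module of highest weight $x-\rho$, for $x$ sufficiently dominant. That module has quantum dimension $\delta(x)/\delta(\rho)$, so the result is $\sum_\nu\varphi_\nu(x)z(x+\nu)\delta(x+\nu)/\delta(x)$. This is the first assertion. As $D$ acts faithfully on $\delta Z$, the map $\Pi$ is a homomorphism to $D^W$.

The Dehn twist along the fibre multiplies $\varphi_\nu$ by the ratio $q^{\pm((x+\nu,x+\nu)-(x,x))}$ of ribbon scalars. The twist along the meridian extends over the solid torus, where it acts on $\delta Z$ by $\se^\mu\mapsto q^{\pm(\mu,\mu)}\se^\mu$, up to a constant. So the two twists induce the standard generators of the action of $\SL_2(\Z)$ on $D$. The half-turn replaces $\varphi$ by its dual, which gives the last assertion because $\kappa$ is monoidal.
\end{proof}

For a closed regular point $y$, let $\hat R_y$ be the completed local ring, which is also a completion of $Z$. Let $\cA_y$ be the Karoubi envelope of $\cA\otimes_Z\hat R_y$. Its objects decompose according to their \emph{left point}, that is, their support for the left action of $Z$. An object $U$ has a character $\ch U\in\Z[X]$, recording the generic multiplicities of the $R_\nu$.

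\begin{prop}\label{local}
Let $y$ be a closed regular point.
\begin{enumerate}
\item The characters of the indecomposable objects of $\cA_y$ form a basis of $\Z[X]$.
\item The functor $\kappa$ identifies the objects with left point $y$ with $\cH(\hat R_y,\Gamma_y)$. If $\gamma\in\Gamma$ carries $(y,\Phi_y^+)$ to a regular $(y',\Phi_{y'}^+)$, then the bimodule of its graph is an object of $\cA_y$.
\item For $V\in\cA$, the $\hat R_y$-module $\int^{U\in\cA_y}\Hom(U,V\otimes U)$ is free.
\item The map $\Pi$ induces an isomorphism $\hat R_y\otimes_Z\Tr\cA\cong\hat R_y\otimes_RD$.
\end{enumerate}
\end{prop}

\begin{proof}
Lift $y$ to $x\in\fh$. Replacing $x$ by an $H$-conjugate only twists characters by an element of $W$, so we may assume that $x$ is maximal in $Hx\cap(x+Q)$. Then $M(x)$ is projective and has no maps to $M(x+\nu)$ for $\nu\ne0$. By Theorem~\ref{JL} and a dimension count,
\[
    \cA(V,V')\otimes_Z\C_x=\Hom_\cO(V\otimes M(x),V'\otimes M(x)).
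\]
Lifting idempotents, the indecomposable objects of $\cA_y$ correspond to some of the indecomposable projectives of $\cO$ with weights in $x-\rho+X$, and $\ch$ records Verma multiplicities. The classes of all these projectives form a basis of $\Z[X]$. In particular, objects of $\cA_y$ are determined by their characters.

We next construct objects. Write $x=u+\tau v$ with $u,v$ real, so that $u$ lies in the open dominant chamber of $\Phi_y^+$. If $\nu-\nu'\in Q$, the graphs supporting $R_\nu$ and $R_{\nu'}$ meet in codimension one over $\hat R_y$ only when $u+\nu$ and $u+\nu'$ are related by a reflection of $\Phi_y$. Since $\kappa(V)\otimes_Z\hat R_y$ is free, its generic decomposition by $W(\Phi_y)$-orbits of $u+\nu$ extends over $\hat R_y$. By Theorem~\ref{kappa}, this is a decomposition in $\cA_y$.

Suppose that $u'=u+\nu$ lies in the closed dominant chamber, and let $V$ be simple with extremal weight $\nu$. For $w\in W(\Phi_y)$ we have $|wu'-u|>|\nu|$ unless $wu'=u'$. So $V$ has a summand $\theta_\nu$ of rank one, with character $\nu$. If $u'$ lies in the open chamber, $\theta_\nu$ is the bimodule of a graph, and all the graphs in (b) arise in this way. If $u'$ lies on the wall of $s$ and on no other, the completion of $Z$ at the left point is $\hat R_y^s$, and $\theta_\nu^*\otimes\theta_\nu=B_s$. Each simple $s$ occurs, because coroots are primitive in $Y$.

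The characters of the objects $\theta_\nu\otimes B_{s_1}\otimes\dots\otimes B_{s_j}$ span $\Z[X]$. Hence every indecomposable projective occurs, and every object is a summand of a sum of these objects. This proves (a) and (b).

For (c), fix a left point. The corresponding part of $\cO$ is the module category of a finite-dimensional quasi-hereditary algebra $B$, with $j$ standard modules $\Delta_a$ and costandard modules $\nabla_a$. Let $\Psi$ be $V\otimes-$ followed by projection to this part. Modulo the maximal ideal, our coend is $\Psi\otimes_{B\otimes B^{\mathrm{op}}}B$. The bimodule $B$ is filtered by the $\Delta_a\otimes\nabla_a^*$, so this space has dimension at most
\[
    \sum_a\dim\Hom(\Psi\Delta_a,\nabla_a)=j\dim V[0].
\]
This number is the generic rank of the coend, which is therefore free by Nakayama's lemma. For $V=\one$, the map in (d) is onto by (a), and so it is an isomorphism by comparing ranks at each left point.
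\end{proof}

\subsection{Dehn filling}

Let $\Gamma$ act on $D$, with $X$ acting by left multiplication and $W$ by conjugation. If $E$ is a $\Gamma$-equivariant $R$-module, then $E^W$ is a left $\Tr\cA$-module via $\Pi$, and a right module via the half-turn. Since $H_0(X,E\otimes_RD)=E$, we have
\begin{equation}\label{tensor}
    E^W\otimes_{\Tr\cA}N=H_0(\Gamma,E\otimes_RD\otimes_{\Tr\cA}N)
\end{equation}
for every left module $N$. Let $\cL=\se^\rho R$, with the action of $\Gamma$ twisted by $\det$. Then $\cL\otimes_R\cL=R$, and $\cL^W=\delta Z$ is the skein module of the solid torus.

\begin{prop}\label{fill}
If a solid torus is glued to a boundary component of a compact oriented $3$-manifold $M'$, the resulting skein module is $Z\otimes_{\Tr\cA}\Sk_G(M')$.
\end{prop}

\begin{proof}
Let $B(V)=\int^U\cA(U,V\otimes U)$ be the skein module of $T^2\times[0,1]$ with a point labelled $V$ on one end. Filling the other end gives a surjection $Z\otimes_{\Tr\cA}B(V)\to\cA(\one,V)$. By the cutting formula, it suffices to show that its kernel $K(V)$ is zero for all $V$. The kernel is a $Z$-module through the marked end. We show that it vanishes after base change to the completion of $Z$ at each closed point $y$.

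Let $y$ be regular. After base change, $\cL\otimes_RD\otimes_{\Tr\cA}B(V)$ is a direct sum of pieces supported at the points of the orbit $\Gamma y$, and $\Gamma$ permutes these transitively. By Proposition~\ref{local}(c),(d), the piece at $y$ is torsion-free. Generically it consists of $\dim V[0]$ copies of the graph of each element of $\Gamma_y$, and $\Gamma_y$ permutes these graphs freely. So, by \eqref{tensor}, $Z\otimes_{\Tr\cA}B(V)$ becomes torsion-free of rank $\dim V[0]$. This is the rank of $\cA(\one,V)$, so the kernel vanishes.

Let $y$ be arbitrary. It is the left point of an object $\theta=\theta_\nu$ of $\cA_{y'}$ for some regular $y'$. The bimodule $\theta\otimes\theta^*$ is $\hat R_y$, which is a sum of copies of the completion of $Z$. So the unit object is a summand of $\theta\otimes\theta^*$. Hence $K(V)$, completed at $y$, is a summand of $K(\theta\otimes\theta^*\otimes V)$. Moving $\theta$ around the annulus identifies the latter with $K(\theta^*\otimes V\otimes\theta)$, which is zero because $y'$ is regular.
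\end{proof}

\begin{defin}\label{Edef}
For coprime integers $r\ge1$ and $p$, let $E_{r,p}$ be the span of the functions
\[
    g_\mu(x)=q^{(p(x,x)+2(\mu,x))/r}\,[\mu],\qquad\mu\in(r+1)\rho+X,
\]
with values in the vector space whose basis consists of the classes $[\mu]$ of $\mu$ modulo $rX$. It is a free $R$-module. It is $\Gamma$-equivariant: $W$ acts on $x$ and on $[\mu]$, while $t_\nu$ replaces $x$ by $x+\nu$ and $[\mu]$ by $[\mu+p\nu]$.
\end{defin}

Define $\Gamma^k$-equivariant quasi-coherent sheaves on $T^k$ by
\[
    E=E_{r_1,p_1}\boxtimes\dots\boxtimes E_{r_k,p_k},\qquad
    F=(\cL\otimes_RD)^{\otimes k}\otimes_{(\Tr\cA)^{\otimes k}}N(\Sigma;\cA).
\]

\begin{cor}\label{coinv}
We have $\Sk_G(M)\cong H_0(\Gamma^k,E\otimes_{R^{\otimes k}}F)$.
\end{cor}

\begin{proof}
By Lemma~\ref{Pi}, the solid torus of slope $(r,p)$ has skein module $(\cL')^W$, where $\cL'$ is the pullback of $\cL$ along $D_{\lambda,\nu}\mapsto D_{r\lambda+p\nu,\,c\lambda+d\nu}$, with $rd-pc=1$. This fixes our sign convention for the $p_i$; the other convention reverses the orientation of $M$, which does not affect dimensions. A direct check on the generators $\se^\lambda$ and $t_\nu$ shows that
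\[
    \se^\rho\otimes\se^\mu\mapsto q^{-c(\mu,\mu)/r}g_{\mu+r\rho},\qquad\mu\in\rho+X,
\]
is an equivariant isomorphism $\cL\otimes_R\cL'\to E_{r,p}$. Now apply Proposition~\ref{fill} and \eqref{tensor} at each boundary component.
\end{proof}

\section{The cuspidal filtration}\label{sec:cusp}

In this section we determine the structure of the sheaf $F$. Let $\Delta$ denote the diagonal embeddings $T\to T^k$ and $\Gamma\to\Gamma^k$. By \eqref{coend} and Theorem~\ref{kappa}, each section of $F$ is supported on finitely many $\Gamma^k$-translates of $\Delta(T)$. Finitely many translates of the regular locus cover $T$, so it is enough to study $F$ at regular diagonal points. For regular $y$, put
\[
    \cH_y=\cH(R_y,\Gamma_y),\qquad N_y=N(\Sigma;\cH_y).
\]

\begin{prop}\label{stalk}
For each regular point $y$ of the scheme $T$, there is an isomorphism $F_{\Delta(y)}\cong N_y$. These isomorphisms have the following properties.
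\begin{enumerate}
\item If $y$ lies in the closure of $y'$, the map $N_y\to N_{y'}$ replaces each label by its stalk at the diagonal point over $y'$, and the coupon by the corresponding component.
\item An element $\gamma$ in the $i$-th factor of $\Gamma_y^k$ acts by the loop $\det(\gamma)[\gamma]$ at the $i$-th circle.
\item If $\gamma\in\Gamma$ carries $(y,\Phi_y^+)$ to $(y',\Phi_{y'}^+)$, then $\Delta(\gamma)\colon N_y\to N_{y'}$ is transport of structure.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition~\ref{local}(d), over the regular locus $F$ is the pullback of $N(\Sigma;\cA)$ from $(\Spec Z)^k$, tensored with $\cL^{\boxtimes k}$. Let $V_y$ be the stalk of $R\otimes_Z\kappa(V)\otimes_ZR$ at the diagonal point over $y$. Since $Z\to R$ is \'etale at $y$ and all supports are unions of graphs, $V_y\otimes_{R_y}V'_y$ is a summand of $(V\otimes V')_y$. It is the summand on which the intermediate copy of $Z$ is supported at the diagonal point. Projecting coupons to these summands defines a $Z^{\otimes k}$-linear map from $N(\Sigma;\cA)$ to nets labelled by the $V_y$.

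We claim that the $V_y$ generate $\cH_y$, and that this map induces an isomorphism on the stalk at $\Delta(y)$. Both claims can be checked after faithfully flat base change. The algebraic closure of the residue field of $y$ is isomorphic to $\C$ over $\Q(q^\Q)$, so we may assume that $y$ is closed, and we may then complete. The space of coupons in \eqref{coend} now splits according to the points of $\Spec Z$ assigned to the gaps between the tensor factors. Every gap lies in a region along a boundary circle, so only the constant assignment $y$ contributes. Both claims follow from Proposition~\ref{local}(b). Property (a) is clear from the construction.

If $\gamma$ acts on functions as $t_\nu w$, then it acts on completed stalks by the loop whose image under $\Pi$ is $t_\nu$. By Proposition~\ref{local}(d), this loop is $[\gamma]$ in case (b), and is labelled by the graph of $\gamma$ in case (c). It is drawn using the pivotal structure of $\cA$. By Lemma~\ref{Pi}, this differs from the pivotal structure of $\cH_y$ by the automorphism acting on the graph of $\gamma$ as $\gamma(\delta)/\delta$. By Lemma~\ref{pivot}, the two actions at the $i$-th circle are conjugate by $\delta^{w_i}$. Since $w_i$ is odd, multiplication by $\delta^{w_i}$ trivializes $\cL$ over the regular locus. We use these trivializations to define the isomorphism, and (b) follows.

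Finally, invertible loops of dimension $\det\gamma$ along all $k$ circles act as transport of structure multiplied by $(\det\gamma)^{\chi(\Sigma)}=(\det\gamma)^k$. This gives (c).
\end{proof}

Recall that a flat $S$ is an irreducible component of the fixed locus in $T$ of a subgroup of $\Gamma$. We identify it with its generic point. It is a translate of a subtorus with Lie algebra $\fz_S=\fh^{\Gamma_S}$, where $\Gamma_S$ acts through linear parts. Let $\fa_S=\fz_S^\perp$. The exponential map identifies the formal neighbourhood of $S$ with the product of $S$ and the formal neighbourhood of $0\in\fa_S$. There are finitely many orbits of flats by cocompactness, and each contains a regular flat.

In any space $N=N(\Sigma;\cH(\Lambda,\Gamma'))$, let $N^d$ be the $(\Gamma')^k$-submodule generated by the nets for which the supports of all the labels fix a common subspace of $\fh$ of dimension $d$.

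\begin{defin}
The \emph{cuspidal space} of a regular flat $S$ is
\[
    C_S=N/N^{\dim S+1},\qquad N=N\big(\Sigma;\cH(\C[\fa_S],\Gamma_S)\big).
\]
\end{defin}

This is a graded module over $\C[\fa_S]^{\otimes k}$. It has an explicit finite presentation, since there are finitely many indecomposable labels. Invariant functions are central in the categories $\cH$, so \eqref{coend} and the submodules $N^d$ commute with flat base change of the ring of invariants. We use this without further comment.

Call a flat $S$ through a regular point $y$ \emph{standard} at $y$ if $\Gamma_S$ is the stabilizer in $\Gamma_y$ of a vector in the closed dominant chamber of $\Phi_y^+$. Every flat through $y$ is $W_y$-conjugate to a standard one. For standard $S$, the group $W_S$ is a standard parabolic subgroup of $W_y$, and $\Omega_S\subseteq\Omega_y$. So $\cH_{y,S}=\cH(R_y,\Gamma_S)$ is a full subcategory of $\cH_y$. Let $N_{y,S}\subseteq N_y$ be the span of the nets labelled in this subcategory. It is stable under $\Gamma_S^k$.

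\begin{lem}\label{standard}
\begin{enumerate}
\item The $\Gamma_y^k$-module $N_y^d$ is generated by the $N_{y,S}$ with $S$ standard and $\dim S\ge d$.
\item The space $C_S$ is finite-dimensional. If $S$ is standard at $y$ and $N=N(\Sigma;\cH_{y,S})$, then $N/N^{\dim S+1}=C_S\otimes\cO_{S,y}$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Suppose that the supports of the labels generate a subgroup $\Gamma'$. Let $J$ be the set of simple reflections in $\Gamma'$, and let $\Omega'=\Omega_y\cap\Gamma'$. By the description of supports, the labels lie in $\cH(R_y,W_J\rtimes\Omega')$. The group $\Omega'$ preserves the face of the dominant chamber defined by $J$, so its fixed space meets the interior of that face. Hence the fixed space of $W_J\rtimes\Omega'$, which contains that of $\Gamma'$, defines a standard flat.

(b) Let $y'\ne S$ be a point whose closure contains $S$. Then $\Gamma_{y'}=\Gamma_{S'}$ for a flat $S'$ larger than $S$. After conjugating by $W_S$, this flat is standard at $S$, and then $N_{y'}$ is generated by the image of $N_{S,S'}$. So the finitely generated module $N_S/N_S^{\dim S+1}$ vanishes at $\Delta(y')$ and its translates, and has finite length. Base change to $\C(S)[[\fa_S]]$ shows that the graded module $C_S$ is finite-dimensional. Base change to $\cO_{S,y}[[\fa_S]]$ then gives the second assertion.
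\end{proof}

In particular, $N_S/N_S^{\dim S+1}=C_S\otimes\C(S)$. Let $\Xi_S$ be the stabilizer of $\Delta(S)$ in $\Gamma^k$. It is generated by $\Gamma_S^k$ and by the diagonal elements preserving $(S,\Phi_S^+)$. By Proposition~\ref{stalk}, it acts on $C_S\otimes\C(S)$ by the tensor product of its action on $\C(S)$ and an action on $C_S$. On $C_S$, the first generators act by signed loops and the second by transport of structure. The lattice $X_S=X\cap\fz_S$, embedded diagonally, has finite index in $\Xi_S$ and acts trivially on $C_S$.

By translation we obtain, for each $\Gamma^k$-translate $\mathbf S$ of a diagonal flat, a space $C_{\mathbf S}$ and a map of sheaves
\[
    c_{\mathbf S}\colon F\to C_{\mathbf S}\otimes\C(\mathbf S).
\]
These form a $\Gamma^k$-equivariant family.

\begin{lem}\label{conj}
Let $y$ be a closed regular point, and let $S,S'$ be standard at $y$. If $\boldsymbol\gamma\in\Gamma_y^k$ carries $\Delta(S)$ to $\Delta(S')$, then $\boldsymbol\gamma N_{y,S}=N_{y,S'}$.
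\end{lem}

\begin{proof}
We may complete at $y$. Multiplying by an element of $\Gamma_S^k$, we may assume that $\boldsymbol\gamma=\Delta(\gamma)$, where $\gamma$ carries the simple roots of $S$ to those of $S'$. By the braid relations, conjugation by $F_\gamma$ carries the generators $\Lambda_\omega$ of $\cH_{y,S}$ to those of $\cH_{y,S'}$. It also carries $F_s$ to $F_{s'}$, where $s'=\gamma s\gamma^{-1}$. Now $B_s$ is the cone of a generator of the cyclic module $\Hom(\one[-1],F_s)$, so $B_s$ is carried to $B_{s'}$.

Take a net labelled in $\cH_{y,S}$, add a loop $F_\gamma$ along every boundary circle, and push the loops into the bands. Each label is conjugated by $F_\gamma$, and so becomes homotopy equivalent to an object of $\cH_{y,S'}$. Lemma~\ref{euler} gives $\boldsymbol\gamma N_{y,S}\subseteq N_{y,S'}$, and equality follows by symmetry.
\end{proof}

\begin{prop}\label{PBW}
Let $y$ be a closed regular point. The maps $c_{\mathbf S}$, for $\mathbf S$ of dimension $d$ through $\Delta(y)$, induce an isomorphism
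\[
    N_y^d/N_y^{d+1}\cong\bigoplus_{\mathbf S}C_{\mathbf S}\otimes\cO_{\mathbf S,\Delta(y)}.
\]
\end{prop}

\begin{proof}
Let $S$ be standard of dimension at least $d$. We claim that $c_{\mathbf S}$ kills $N_{y,S}$ unless $\mathbf S=\Delta(S)$. The module $N_{y,S}$ is supported on $\Gamma_S^k\Delta(T)$ and is stable under $\Gamma_S^k$, so we may assume that $\mathbf S=\Delta(S')$. At $S'$, the labels have supports in $\Gamma_S\cap\Gamma_{S'}$. This group fixes $\fz_S+\fz_{S'}$, which has dimension greater than $d$ unless $S=S'$. The claim follows.

By Lemma~\ref{standard}(a), the maps $c_{\mathbf S}$ therefore kill $N_y^{d+1}$. If $\dim S=d$, the image of $N_{y,S}$ in $N_y^d/N_y^{d+1}$ is a quotient of $C_S\otimes\cO_{S,y}$ by Lemma~\ref{standard}(b), and $c_{\Delta(S)}$ maps it back isomorphically onto this module. The $\Gamma_y^k$-translates of these images span $N_y^d/N_y^{d+1}$. By Lemma~\ref{conj}, there is exactly one translate for each $\mathbf S$.
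\end{proof}

\begin{theo}\label{filtration}
For each $d$, the maps $c_{\mathbf S}$ define an equivariant map
\[
    c^d\colon F\to\bigoplus_{\dim\mathbf S=d}C_{\mathbf S}\otimes\C(\mathbf S).
\]
Put $F^0=F$ and $F^{d+1}=F^d\cap\ker c^d$. Then $F^d=0$ for $d>\dim T$, and $c^d$ identifies $F^d/F^{d+1}$ with $\bigoplus_{\dim\mathbf S=d}C_{\mathbf S}\otimes\C[\mathbf S]$.
\end{theo}

\begin{proof}
We must first show that a section $f$ has only finitely many nonzero images $c_{\mathbf S}(f)$. By the remarks at the start of the section, it suffices to consider regular diagonal flats, and to take for $f$ a single net. Its labels involve the graphs of a finite subset $I\subseteq\Gamma$. At a flat $S$, they have supports in $I\cap\Gamma_S$. So $c_{\Delta(S)}(f)=0$ unless $S$ is a component of the fixed locus of a subset of $I$, and there are finitely many such components.

By Proposition~\ref{PBW} and induction on $d$, the stalk of $F^d$ at $\Delta(y)$ is $N_y^d$ for each closed regular $y$. The remaining assertions hold at these stalks, and hence everywhere by equivariance.
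\end{proof}

\section{The dimension formula}\label{sec:main}

We can now compute the coinvariants in Corollary~\ref{coinv}. For a flat $S$, let $E_S$ be the restriction of $E$ to $\Delta(S)$, and put
\[
    \Theta_S=H_0(X_S,E_S).
\]
This space is explicit. Lift $S$ to an affine subspace $x_0+\fz_S$ with $x_0\in\fa_S$, and let $z$ be the coordinate on $\fz_S$. Then $E_S$ has a basis of functions
\begin{equation}\label{basis}
    q^{e(z,z)+2(\lambda,z)}\,[\mu_1]\otimes\dots\otimes[\mu_k],
\end{equation}
where $\lambda$ runs over the projection to $\fz_S$ of $\sum_i\mu_i/r_i+X$. An element $\nu\in X_S$ replaces $\lambda$ by $\lambda+e\nu$ and $[\mu_i]$ by $[\mu_i+p_i\nu]$, and multiplies by $q^{e(\nu,\nu)+2(\lambda,\nu)}$. If $e\ne0$, then $E_S$ is a free $\C[X_S]$-module of finite rank. If $e=0$, then $\Theta_S$ is the space of coinvariants of the finite-dimensional permutation module spanned by the functions with $\lambda=0$.

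\begin{theo}\label{main}
Let $G$ be a simply connected simple group or $\GL_n$, and let $M$ be the Seifert manifold of genus $g$ with invariants $(r_1,p_1),\dots,(r_k,p_k)$. Then
\[
    \Sk_G(M)\cong\bigoplus_S(C_S\otimes\Theta_S)^{\Xi_S},
\]
where $S$ runs over regular representatives of the $\Gamma$-orbits of flats.
\end{theo}

\begin{proof}
Tensor the filtration of Theorem~\ref{filtration} with the vector bundle $E$. The subquotients are sums of modules induced from the $\Xi_S$-modules
\[
    V_S=E\otimes_{R^{\otimes k}}(C_S\otimes\C[S]).
\]
For $a\in\fa_S$, the function $g_\mu(x_0+z+a)$ is $g_\mu(x_0+z)$ times an invertible power series in $a$, and such series act invertibly on $C_S$. Hence $V_S\cong C_S\otimes E_S$ as modules over $\C[S]$ and $X_S$. Filter $C_S$ by degree. This filtration of $V_S$ splits over $X_S$, and on its associated graded module the isomorphism is $\Xi_S$-equivariant. Since $\Xi_S/X_S$ is finite, $H_0(\Xi_S,V_S)\cong(C_S\otimes\Theta_S)^{\Xi_S}$.

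By Corollary~\ref{coinv} and Shapiro's lemma, it remains to show that each map
\[
    H_0(\Gamma^k,E\otimes F^d/F^{d+1})\to H_0(\Gamma^k,E\otimes F/F^{d+1})
\]
is injective. If $e\ne0$, every $V_S$ is free over $\C[X_S]$. So $H_1(\Gamma^k,E\otimes F/F^d)=0$, and injectivity follows.

Suppose that $e=0$. The map $c^d$ is defined on all of $F/F^{d+1}$, so it is enough to show that the inclusion $V_S\to V_S\otimes_{\C[S]}\C(S)$ is injective on $X_S$-coinvariants. Choose a translation-invariant total order on the characters of $S$, and expand rational functions as series with well-ordered support. This commutes with $X_S$, which rescales each character. Taking the terms \eqref{basis} with $\lambda=0$ is then an $X_S$-equivariant retraction onto the part of $V_S$ with $\lambda=0$. That part carries all the coinvariants of $V_S$.
\end{proof}

\begin{eg}\label{lens}
Let $g=0$ and $k=1$, with invariant $(r,p)$ and $p>0$. Then $M$ is a lens space with fundamental group of order $p$. Here $\Sigma$ is a disc and there are no labels, so $C_T=\C$ and all other $C_S$ vanish. The group $\Gamma$ permutes the functions $q^{(\mu,\mu)/(rp)}g_\mu$, so $\dim\Sk_G(M)$ is the number of orbits of $W\ltimes pX$ on $(r+1)\rho+X$. For $F_4$ this is the coefficient of $t^p$ in $1/\big((1-t)(1-t^2)^2(1-t^3)(1-t^4)\big)$.
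\end{eg}

\section{Closed formulas in type $A$}\label{sec:A}

Throughout this section, $\Lambda=\C[x_1,\dots,x_m]$ with $\deg x_j=1$, and
\[
    N_m=N\big(\Sigma;\cH(\Lambda,\fS_m)\big).
\]
Let $C_m$ be the cuspidal space for $\fS_m$. We identify $\Tr\cH(\Lambda,\fS_m)$ with $\Lambda\rtimes\fS_m$ (see \cite{EL16}, or Proposition~\ref{local}(d)), letting $w$ correspond to $\det(w)[w]$. The graded Frobenius character $\ch$ of an $\fS_m^k$-module is a symmetric function in $k$ sets of variables $\mathbf x_1,\dots,\mathbf x_k$, with the degree recorded by $t$.

For a partition $\nu$, put $n(\nu)=\sum_j(j-1)\nu_j$ and $b_\nu(t)=\prod_j\prod_{i=1}^{a_j(\nu)}(1-t^i)$. Let $Q'_\nu=\sum_\lambda K_{\lambda\nu}(t)s_\lambda$ be the transformed Hall--Littlewood function. Let $\fz_\nu\subseteq\C^m$ be the fixed space of the Young subgroup $\fS_\nu$. Let $O_\nu$ be the ring of functions on $\fz_\nu$ invariant under permutations of equal blocks; it has Hilbert series $1/b_\nu(t)$.

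We use the following theorem of Kato \cite{Kat17,Kat22}. The graded $\Lambda\rtimes\fS_m$-modules form an affine highest weight category. The standard module $\widetilde K_\nu$ is the largest quotient of the projective cover of the Specht module of $\nu$ whose constituents all dominate $\nu$; any total order refining dominance gives the same module. It is free of rank $m!/\prod_j\nu_j!$ over its endomorphism ring $O_\nu$, to which $\Lambda^{\fS_m}$ maps by restriction, and $\ch\widetilde K_\nu=Q'_\nu/b_\nu$.

\subsection{The cuspidal spaces}

\begin{prop}\label{cells}
The module $N_m$ has a filtration indexed by the partitions $\nu$ of $m$. Its subquotients are the $k$-fold tensor products $\widetilde K_\nu\otimes_{O_\nu}\dots\otimes_{O_\nu}\widetilde K_\nu$, generated in degree $\chi(\Sigma)n(\nu)$. Orientation-preserving diffeomorphisms of $\Sigma$ act on them by permuting the factors. In particular,
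\begin{equation}\label{chN}
    \ch N_m=\sum_{\nu\vdash m}\frac{t^{(2-2g-k)n(\nu)}}{b_\nu(t)}\prod_{i=1}^kQ'_\nu(\mathbf x_i;t).
\end{equation}
\end{prop}

\begin{proof}
We work in the pivotal $2$-category of singular Soergel bimodules \cite{Wil11,ESW17}, in which a region labelled $\mu$ carries the ring $\Lambda^{\fS_\mu}$. We label the boundary regions by $(1^m)$, so the space of nets is still $N_m$, by \eqref{coend}. Let $\pi_\mu=|\fS_\mu|^{-1}\sum_{w\in\fS_\mu}[w]$. The classes of the indecomposable $(\mu,\mu')$-bimodules form a basis of $\pi_\mu\C[\fS_m]\pi_{\mu'}$ \cite{Wil11}.

Order partitions lexicographically. By Young's rule, $\pi_\mu\C[\fS_m]\pi_\mu$ is spanned by $\pi_\mu$ modulo the ideal generated by the $\pi_{\mu'}$ with $\mu'\succ\mu$. Hence each indecomposable $(\mu,\mu)$-bimodule other than the identity is a summand of a bimodule that factors through some $\mu'\succ\mu$.

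\emph{Spanning.}
Let $N_{\succeq\mu}$ be the span of the nets containing a region labelled by a partition $\succeq\mu$. Choose a cell decomposition of $\Sigma$ with one face and with all vertices on the boundary. Given a net with a region labelled $\mu$, enlarge this region until it fills the face. The interior edges are then labelled by $(\mu,\mu)$-bimodules, and modulo $N_{\succ\mu}$ they can be erased. What remains lies in collars of the boundary circles.

Let $\theta$ be the $(\Lambda^{\fS_\mu},\Lambda)$-bimodule $\Lambda$. Let $n_\mu$ be the net with a loop $\theta$ along each boundary circle and with $\mu$ in the interior. Its degree is $\chi(\Sigma)$ times the degree of the Frobenius extension $\Lambda^{\fS_\mu}\subseteq\Lambda$, that is, $\chi(\Sigma)n(\nu)$, where $\nu$ is the transpose of $\mu$. Since $\theta\otimes\theta^*$ is a sum of copies of the identity, $n_\mu$ generates $N_{\succeq\mu}/N_{\succ\mu}$ over $(\Lambda\rtimes\fS_m)^{\otimes k}$.

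At each circle, $n_\mu$ is fixed by $\pi_\mu$, and the ideal generated by the $\pi_{\mu'}$, $\mu'\succ\mu$, acts by zero on this subquotient. With our sign convention $\pi_\mu$ is an antisymmetrizer, so the quotient of $(\Lambda\rtimes\fS_m)\pi_\mu$ by this ideal is $\widetilde K_\nu$. An endomorphism of $\widetilde K_\nu$ is a loop with $\mu$ on both sides. It therefore acts as a polynomial in the interior region, and can be moved from one circle to another. We obtain a surjection
\begin{equation}\label{onto}
    \widetilde K_\nu\otimes_{O_\nu}\dots\otimes_{O_\nu}\widetilde K_\nu\twoheadrightarrow N_{\succeq\mu}/N_{\succ\mu},
\end{equation}
compatible with diffeomorphisms.

\emph{Independence.}
The source of \eqref{onto} is free over $O_\nu$ of rank $\ell=(m!/\prod_j\nu_j!)^k$, and $\Spec O_\nu$ maps birationally onto the image of $\fz_\nu$ in $\C^m/\fS_m$. So it suffices to show that the target has length at least $\ell$ at the generic point of this image. By \eqref{onto}, the subquotient for $\mu'\prec\mu$ vanishes there, because the transpose of $\mu'$ does not refine $\nu$. We may therefore replace the target by $N_m/N_{\succ\mu}$.

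Localize labels at the generic point of $\fz_\nu$, as in Proposition~\ref{stalk}(a). This gives nets of Soergel bimodules for $\fS_\nu$. Killing all indecomposable objects other than the unit is a monoidal functor to $\C(\fz_\nu)$-vector spaces. We obtain a map $N_m\to\C(\fz_\nu)$ of $\Lambda^{\otimes k}$-modules which sends the empty net to $1$.

This map kills $N_{\succ\mu}$. Indeed, the coupon of a net in $N_{\succ\mu}$ factors through a bimodule $B$ which itself factors through some $\mu'\succ\mu$. The multiplicity of the unit in the localization of $B$ is $\sum_{\gamma\in\fS_\nu}\det(\gamma)m_\gamma$, since this sum is zero for every other indecomposable object. For $B$ the sum vanishes, because $\mu'$ is not dominated by $\mu$, so that every conjugate of $\fS_{\mu'}$ shares a transposition with $\fS_\nu$.

Thus the support of $N_m/N_{\succ\mu}$ contains $\Delta(\fz_\nu)$ and all its $\fS_m^k$-translates. Their union has degree $\ell$ over the image of $\fz_\nu$, as required.
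\end{proof}

For a tuple $\bmu=(\mu_1,\dots,\mu_k)$ of compositions of $m$, let $A_\bmu(u)$ count the isomorphism classes of absolutely indecomposable systems consisting of an $m$-dimensional space over a field with $u$ elements, $g$ endomorphisms, and $k$ flags of types $\mu_i$. These are the Kac polynomials of the introduction with $\alpha_0=m$. Put $A_m(u)=\sum_\bmu A_\bmu(u)\mathbf x^\bmu$. Hua's formula \cite{Hua00}, in the form given in \cite[\S3]{HLRV13}, states that
\begin{equation}\label{hua}
    \sum_\nu\frac{u^{(g-1)|\nu|+(2g-2+k)n(\nu)}}{b_\nu(u^{-1})}\prod_{i=1}^kQ'_\nu(\mathbf x_i;u^{-1})
    =\Exp\Big(\sum_{m\ge1}\frac{A_m(u)}{u-1}\Big),
\end{equation}
where $\Exp$ is the plethystic exponential.

\begin{cor}\label{kac}
We have $\ch C_m=t^{1+(g-1)m}A_m(t^{-1})$. In particular, the invariants of $\fS_{\mu_1}\times\dots\times\fS_{\mu_k}$ in $C_m$ have dimension $A_\bmu(1)$.
\end{cor}

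\begin{proof}
Apply Proposition~\ref{PBW} to $\GL_m$ at the point $\rho$, whose stabilizer is $\fS_m$, and complete. The standard flats are indexed by compositions $\lambda$ and have cuspidal spaces $\bigotimes_jC_{\lambda_j}$. The inclusions of the subcategories $\cH_{y,S}$ preserve degrees. By Proposition~\ref{stalk}(c), permutations of equal blocks permute the tensor factors without signs. Hence
\[
    \sum_{m\ge0}\ch N_m=\Exp\Big(\sum_{m\ge1}\frac{\ch C_m}{1-t}\Big).
\]
Now compare \eqref{chN} with \eqref{hua} at $u=t^{-1}$.
\end{proof}

\subsection{The general linear groups}

Let $\bA_m$ be the polynomial representation of $\GL_{r_1}\times\dots\times\GL_{r_k}$ with character $A_m(1)$. By Corollary~\ref{kac} and Schur--Weyl duality,
\[
    \bA_m=\Big(C_m\otimes\bigotimes_i\C[\Z/r_i]^{\otimes m}\Big)^{\fS_m^k},\qquad
    \dim\bA_m=\sum_{\alpha_0=m}A_\alpha(1).
\]
Define elements $\mathsf a,\mathsf b$ of this product of groups by letting them act on $\C[\Z/r_i]$ as $[j]\mapsto\exp(2\pi\sqrt{-1}\,j/r_i)[j]$ and $[j]\mapsto[j+p_i]$, respectively.

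\begin{theo}\label{GL}
We have $\sum_{n\ge0}\dim\Sk_{\GL_n}(M)\,t^n=\prod_{m\ge1}(1-t^m)^{-c_m}$, where
\[
    c_m=\begin{cases}
        m\,|e|\dim\bA_m&\text{if }e\ne0,\\
        \dim\bA_m^{\langle\mathsf a,\mathsf b\rangle}&\text{if }e=0.
    \end{cases}
\]
\end{theo}

\begin{proof}
We first remove the shift by $\rho$ in Definition~\ref{Edef}. Replacing $p_i$ by $p_i+j_ir_i$, with $\sum_ij_i=0$, changes neither $M$ nor the $c_m$. So we may assume that, for some $\epsilon\in\{0,1\}$, all the $r_i+\epsilon p_i$ are odd: take $\epsilon=0$ if every $r_i$ is odd, and otherwise use an even $r_i$ to make $p_j$ even whenever $r_j$ is odd. Modulo $X$, the vector $\rho$ is congruent to $\zeta=\frac{n-1}2(1,\dots,1)$. The substitution $x\mapsto x+\epsilon\zeta$ commutes with $\Gamma$, preserves each flat, and replaces the index set of $E_{r_i,p_i}$ by $(r_i+1+\epsilon p_i)\zeta+X=X$.

The orbits of flats are indexed by the partitions $\lambda$ of $n$, and each flat is a $\Gamma$-translate of the centre of a standard Levi subgroup. The spaces $C_S$ and $\Theta_S$ are now tensor products over the blocks, and $\Xi_S$ permutes equal blocks. So Theorem~\ref{main} identifies $\bigoplus_n\Sk_{\GL_n}(M)$, as a graded space, with the symmetric algebra on the contributions of the partitions $(m)$.

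For the partition $(m)$, the basis \eqref{basis} consists of the functions $q^{emz^2+2sz}\bigotimes_i[\mu_i]$, where $\mu_i\in(\Z/r_i)^m$ has coordinate sum $|\mu_i|$ and $s\in\sum_i|\mu_i|/r_i+\Z$. Thus
\[
    (C_m\otimes E_S)^{\fS_m^k}=\bigoplus_{s\in\Q}\bA_m(s),
\]
where $\bA_m(s)$ is the eigenspace of $\mathsf a$ with eigenvalue $\exp(2\pi\sqrt{-1}\,s)$. The generator of $X_S$ maps $\bA_m(s)$ to $\bA_m(s+em)$ by $q^{em+2s}\mathsf b$. This gives the answer when $e=0$. When $e\ne0$, the coinvariants have dimension $\sum_{0\le s<m|e|}\dim\bA_m(s)$. This equals $m|e|\dim\bA_m$, because $\dim\bA_m(s)$ has both periods $1$ and $em$.
\end{proof}

\begin{eg}
For the Poincar\'e sphere, $|e|=1/30$ and the quiver has type $E_8$. There are $30,30,20,15,6,5$ positive roots with coefficient $m=1,\dots,6$ at the trivalent vertex, so $(c_1,\dots,c_6)=(1,2,2,2,1,1)$. These are the numbers of irreducible representations of the binary icosahedral group of dimensions $1,\dots,6$.
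\end{eg}

\subsection{The special linear groups}

\begin{theo}\label{SL}
Formula \eqref{introSL} holds for all $n\ge2$ and $g\ge0$.
\end{theo}

\begin{proof}
Take $k=1$ and $(r_1,p_1)=(1,0)$. Then each $\Theta_S$ is the trivial representation, so we must compute $\sum_S\dim C_S^{\Xi_S}$.

The torus $T$ consists of tuples in $(\C^\times)^n$ with product $1$. The group $\Gamma$ permutes the coordinates, multiplies them by integer powers of $q^2$, and rescales by a positive number to restore the product. So $\Gamma_y$ consists of the permutations that induce a translation, by a rational power of $q$, of the multiset of coordinates of $y$ in $\C^\times/q^{2\Z}$. It follows that each flat has
\[
    \Gamma_S\cong\Big(\prod_j\fS_{\lambda_j}^d\Big)\rtimes\Z/d,\qquad d\mid n,\quad\lambda\vdash n/d.
\]
Such a flat is conjugate to a component of the locus with coordinates $z_jq^{(2i+1-d)/d}$, $0\le i<d$, each repeated $\lambda_j$ times. This locus has equation $\prod_jz_j^{d\lambda_j}=1$, and so it has $d\gcd(\lambda)$ components. No two are conjugate, since $\Gamma$ only permutes the arguments of the coordinates. The image of $\Xi_S$ in $W$ is generated by $\Gamma_S$, by the cyclic rotation of the $d$ blocks belonging to any one $j$, and by the permutations of equal parts of $\lambda$.

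Fix such a flat. The degrees in $\Z/d$ of the $2g$ labels decompose \eqref{coend} into sectors indexed by $\phi\in(\Z/d)^{2g}$. Let $\Sigma^\phi$ be the corresponding $d$-fold cyclic cover of $\Sigma$, built from $d$ discs and $2gd$ bands. The coupon space is a tensor product over the $d$ sheets, so, up to central variables, the sector is $\bigotimes_jN(\Sigma^\phi;\cH_j)$, where $\cH_j$ is the Soergel category of $\fS_{\lambda_j}$.

If the entries of $\phi$ do not generate $\Z/d$, the supports of the labels fix a subspace larger than $\fz_S$, and the sector vanishes in $C_S$. For the remaining $J_{2g}(d)$ sectors, $\Sigma^\phi$ is connected, with genus $d(g-1)+1$ and $d$ boundary circles. Here the supports fix a larger subspace exactly when some simple reflection of some $\fS_{\lambda_j}$ is missing on every sheet. So the sector contributes $\bigotimes_jC_{\lambda_j}$, formed on $\Sigma^\phi$.

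By Corollary~\ref{kac}, the $\fS_{\lambda_j}^d$-invariants in the $j$-th factor have dimension $A_{d(g-1)+1,\,\lambda_j}(1)$. The rotation belonging to $j$ acts on this factor as a deck transformation. It acts trivially on the invariants by Proposition~\ref{cells}, since it has finite order and the invariants in $\widetilde K_\nu$ are free of rank one over $O_\nu$. Taking invariants under permutations of equal parts produces symmetric powers, whose dimensions are the binomial coefficients in \eqref{introSL}.
\end{proof}

\begin{eg}
Formula \eqref{hua} gives $A_{g,1}(1)=1$, $A_{g,2}(1)=g$ and $A_{g,3}(1)=2g^2-g$. These yield the values for $\SL_2$ and $\SL_3$ stated in the introduction. For $g=1$ all $A_{1,m}(1)$ equal $1$, and \eqref{introSL} becomes the Dirichlet convolution of the partition function with $J_3$, as found in \cite{GJV24}.
\end{eg}

\end{document}
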